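# SURFACE SUBGROUPS OF KLEINIAN GROUPS FROM THE INVARIANCE OF HAAR MEASURE

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

A *surface subgroup* is a subgroup isomorphic to $\pi_1(\Sigma)$, where $\Sigma$ is a closed connected orientable surface other than the sphere. A *Kleinian group* is a discrete subgroup of $G={\rm PSL}(2,\mathbb C)$. This paper gives a short proof of the following theorem of Lackenby [10].

**Theorem 1.1.** *Let $\Gamma$ be a finitely generated Kleinian group with a finite subgroup that is not cyclic. If $\Gamma$ is infinite and not virtually free, then it has a surface subgroup.*

When $\Gamma\backslash\mathbb H^3$ is non-compact, this is classical and needs no torsion; the argument is given below. In the compact case our proof needs no torsion either. It therefore also gives a new proof of the surface subgroup theorem of Kahn and Markovic [7].

**Theorem 1.2.** *Every co-compact Kleinian group has a surface subgroup.*

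We know of two earlier routes to Theorem 1.1. Lackenby's builds on work of Lackenby, Long and Reid [11], [12]. It uses the Golod–Shafarevich inequality, Perelman's geometrisation theorem, a theorem of Bowen on free subgroups of lattices [1], and results relating Hausdorff dimension, the Laplacian and Cheeger constants. The route of Kahn and Markovic uses exponential mixing of the frame flow to equidistribute long pairs of pants. It then matches these along their cuffs, and proves incompressibility by estimates that are uniform in the cuff length. Their method has been reworked and extended in [4], [6] and [9], and it underlies current work such as [13].

The proof of Theorem 1.2 given here is self-contained. The only dynamical fact it uses is that the compact manifold $X=\Gamma\backslash G$ has a probability measure invariant under right multiplication by $G$.

Give $G$ a left-invariant Riemannian metric $d$, which descends to $X$. Write $[a,b]=aba^{-1}b^{-1}$. Let
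$$\Pi=\langle a_0,b_0,\dots,a_4,b_4\mid [a_0,b_0]\cdots[a_4,b_4]\rangle,$$
and let $S$ be this set of ten generators. Let $\phi\colon\Pi\to{\rm PSL}(2,\mathbb R)\subset G$ be the holonomy of a closed hyperbolic surface of genus five. We show that the action of $\phi(\Pi)$ on $X$ has approximate finite orbits.

**Theorem 1.3.** *Let $\Gamma$ be a co-compact Kleinian group, and let $\epsilon>0$. Then there is a non-empty finite set $\Omega$ with a right action of $\Pi$, and a map $f\colon\Omega\to X$, such that*
$$d\big(f(\omega)\phi(s),\,f(\omega s)\big)<\epsilon\qquad\text{for all }\omega\in\Omega,\ s\in S.$$

Theorem 1.2 follows from this by a standard local-to-global argument. The strategy is due to Bowen [1], who proved the analogue of Theorem 1.3 for free groups and raised the question for surface groups. Rao [16] has used pairs of pants to prove a related perturbation theorem for quasi-Fuchsian groups of genus two.

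We first dispose of the case of Theorem 1.1 where $\Gamma$ is not co-compact. By Selberg's lemma [18], $\Gamma$ has a torsion-free subgroup of finite index. This is the fundamental group of a non-compact, orientable, irreducible 3-manifold $M$. As it is finitely generated, Scott's theorem [17] provides a compact 3-dimensional submanifold whose inclusion into $M$ is an isomorphism on $\pi_1$. By the loop theorem [5], we can cut this along finitely many discs into pieces $N_i$ with $\pi_1$-injective boundary components. Then $\pi_1(M)$ is the free product of the groups $\pi_1(N_i)$ and a free group.

If some $N_i$ has a boundary component of positive genus, we have a surface subgroup. If not, each component of $\partial N_i$ bounds a ball in $M$. One of these balls contains $N_i$, since otherwise their union with $N_i$ would be a closed 3-manifold inside $M$. So each $\pi_1(N_i)$ is trivial, and $\Gamma$ is finite or virtually free. Thus Theorem 1.1 reduces to Theorem 1.2.

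The difficulty in Theorem 1.3 is the relation of $\Pi$. Bowen's argument turns an invariant measure into a finite action of a free group, but the relator need not act trivially. We divide the work between the five handles.

1. Bowen's argument, applied to the first handle, gives a finite set $L$ on which $a_0$ and $b_0$ act. Their commutator follows $\phi([a_0,b_0])$ up to a small error, which varies from point to point of $X$.
2. We write this error as a product of four small random elements of $G$, each independent of the point to which it is applied (Lemma 3.3). This is the main new step.
3. Each of the other four handles absorbs one of these factors, by a small random deformation. Bowen's argument then gives a finite set, labelled by $L$, on which the relator preserves labels.
4. We modify the action of the first handle so that the relator acts trivially (Lemma 2.2).

## 2. Preliminaries on labelled actions

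All actions are on the right. In this section, $F$ is the free group on $a_0,b_0,\dots,a_{n-1},b_{n-1}$, and $r=[a_0,b_0]\cdots[a_{n-1},b_{n-1}]$. Let $L$ be a finite set of labels.

A *string* is a sequence $(l_0,\dots,l_{4n})$ of labels, thought of as lying along a path that spells $r$. Each generator $s$ appears twice in $r$, and so picks out two ordered pairs $s^+$ and $s^-$ from a string:
$$a_i^+=(l_{4i},l_{4i+1}),\qquad a_i^-=(l_{4i+3},l_{4i+2}),$$
$$b_i^+=(l_{4i+1},l_{4i+2}),\qquad b_i^-=(l_{4i+4},l_{4i+3}).$$
A random string is *balanced* if $s^+$ and $s^-$ have the same distribution, for each generator $s$. This is a separate condition on each *block* $(l_{4i},\dots,l_{4i+4})$.

A *labelled $F$-set* is a non-empty finite set $\Omega$ with an action of $F$ and a map $\lambda\colon\Omega\to L$. Its *$s$-pairs* are the pairs $(\lambda(\omega),\lambda(\omega s))$ for $\omega\in\Omega$. The *string of $\omega$* consists of the labels $\lambda(\omega u)$, where $u$ runs through the $4n+1$ initial subwords of $r$.

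The first lemma is the weight argument of [1, Section 2] and [10, Section 5], with polygons in place of edges.

**Lemma 2.1.** *Given a balanced random string, there is a labelled $F$-set $\Omega$ and an invariant probability measure $\mu$ on $\Omega$, positive at every point, such that the string of a $\mu$-random point has the given distribution. In particular, the string of every point occurs with positive probability, and every $s$-pair of $\Omega$ occurs as $s^+$ with positive probability.*

*Proof.* For a non-negative weighting of the strings, being balanced is a finite system of homogeneous linear equations with integer coefficients. So the balanced weightings form a rational polyhedral cone. The given distribution is therefore a finite sum $\sum t_kW_k$, where $t_k>0$ and each $W_k$ is a non-zero balanced weighting by integers.

It suffices to find, for each such integer weighting $W$, a labelled $F$-set in which exactly $W(\sigma)$ points have string $\sigma$. We then take the disjoint union of these sets, with mass $t_k$ at each point of the $k$th.

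Consider a polygon with corners $0,\dots,4n$, whose first $4n$ sides spell $r$ and whose last side is unmarked. Identifying the two sides marked by each generator gives a surface $\Sigma$ with one boundary component and with $\pi_1(\Sigma)=F$. It has a single vertex. The link of this vertex is an interval, along which the corners occur in the order $0,3,2,1,4,7,6,5,8,\dots,4n$.

For each string $\sigma$, take $W(\sigma)$ copies of the polygon, with corners labelled by $\sigma$. Since $W$ is balanced, we can glue the $s^+$ sides bijectively to the $s^-$ sides, respecting labels. The result is a covering space of $\Sigma$. There is no branching at the vertex, because an interval is simply connected. So $F$ acts on the set of vertices of this cover. Each vertex has a well-defined label, and is corner $0$ of exactly one polygon, which carries its string. $\square$

The second lemma is a variant of the familiar fact that coverings of the boundary of a surface of positive genus extend over the surface, subject to a parity condition (see [15]).

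**Lemma 2.2.** *Suppose that $\langle a_0,b_0\rangle$ acts on $L$. Let $\Omega$ be a labelled $F$-set such that*
$$\lambda(\omega a_0)=\lambda(\omega)a_0,\qquad \lambda(\omega b_0)=\lambda(\omega)b_0,\qquad \lambda(\omega r)=\lambda(\omega)\tag{1}$$
*for all $\omega$. Then there is a labelled $F$-set on which $r$ acts trivially, and which has the same $s$-pairs as $\Omega$ for every generator $s$.*

*Proof.* Write $a=a_0$, $b=b_0$ and $r=[a,b]w$. Let $\alpha_j$ be the permutation of $\Omega$ given by $(b^{-1}w)^jab^j$. It depends only on $j$ modulo $N=|\Omega|!$, and
$$\alpha_{j+1}=b^{-1}w\,\alpha_j\,b.$$
By (1), $\lambda(\omega w)=\lambda(\omega)[a,b]^{-1}$. Since $b^{-1}[a,b]^{-1}ab=a$, induction gives $\lambda(\omega\alpha_j)=\lambda(\omega)a$ for all $j$ and $\omega$.

Label $\Omega\times\mathbb Z/N$ using the first co-ordinate, and define
$$(\omega,j)a=(\omega\alpha_j,\,j),\qquad(\omega,j)b=(\omega b,\,j+1).$$
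For every other generator $s$, define $(\omega,j)s=(\omega s,j)$. This does not change the $s$-pairs of any generator, and
$$(\omega,j)r=(\omega\,\alpha_j\,b\,\alpha_{j+1}^{-1}\,b^{-1}w,\ j)=(\omega,j).\qquad\square$$

## 3. Random points and commutators

From now on, $\Gamma$ is co-compact. For each $x\in X$, the map $g\mapsto xg$ is a Riemannian covering $G\to X$, whether or not $\Gamma$ has torsion. As $X$ is compact, there is $\eta_0>0$ such that all these maps are injective on the ball of radius $\eta_0$ about $1$.

Let $m$ be the Riemannian volume on $X$, scaled to have total mass one. It is invariant under right multiplication, because $G$ is unimodular. A *Haar point* is a random point of $X$ with distribution $m$. Uniform choices from subsets of $X$ are made with respect to $m$.

**Lemma 3.1.** *Let $\lambda$ be a measurable map from $X$ to a finite set of labels. Let $x$ be a Haar point, independent of a random pair $(A,B)\in G\times G$. Then the labels of*
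$$x,\quad xA,\quad xAB,\quad xABA^{-1},\quad x[A,B]$$
*form a balanced block.*

*Proof.* Condition on $(A,B)$. Each of the five points is then a Haar point. The two pairs for the first generator both have the form $(\lambda(y),\lambda(yA))$, with $y$ a Haar point. Those for the second both have the form $(\lambda(y),\lambda(yB))$. $\square$

The next fact is well known (see Goldman [3]).

**Lemma 3.2.** *If $A$ and $B$ are loxodromic with distinct axes, then the commutator map $G\times G\to G$ is a submersion at $(A,B)$.*

*Proof.* Put $H=BA^{-1}B^{-1}$. For $u\in\mathfrak{sl}(2,\mathbb C)$,
$$[Ae^u,B]=A\,e^ue^{-{\rm Ad}(B)u}\,H,\qquad [A,e^uB]=A\,e^ue^{-{\rm Ad}(H)u}\,H.$$
So we need the images of $1-{\rm Ad}(B)$ and $1-{\rm Ad}(H)$ to span $\mathfrak{sl}(2,\mathbb C)$. For a loxodromic element, this image is the orthogonal complement, under the Killing form, of the complex line of infinitesimal screw motions along its axis. The axis of $H$ is the image under $B$ of the axis of $A$, and so is not the axis of $B$. The two images are therefore distinct planes in a 3-dimensional complex vector space. $\square$

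We now come to the key lemma. Splitting off a common part of several distributions is a standard device in coupling arguments, going back to Doeblin (see [14]).

**Lemma 3.3.** *For each $\eta\in(0,\eta_0)$, there is $\delta>0$ with the following property. Partition $X$ into finitely many Borel cells of diameter less than $\delta$. Let $y_0$ and $y_4$ be Haar points that almost surely lie in the same cell. Then, after enlarging the probability space, there are Haar points $y_1,y_2,y_3$ and random elements $\xi_1,\dots,\xi_4$ of $G$ such that, for $1\le j\le4$,*
$$y_j=y_{j-1}\xi_j,\qquad d(\xi_j,1)<\eta,\qquad \xi_j\text{ is independent of }y_{j-1}.$$

The elements $\xi_j$ will not be independent of one another.

*Proof.* Let $U$ be the open ball of radius $\eta$ about $1$ in $G$. Then $yU$ is the ball of radius $\eta$ about $y\in X$, and its volume does not depend on $y$. Choose $\eta'<\eta$ so that balls of radius $\eta'$ have exactly half this volume, and put $\delta=\eta-\eta'$.

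For each cell $P$, let $C_P$ be a ball of radius $\eta'$ centred at a point of $P$. For every $y\in P$, the ball $yU$ is then divided into two halves of equal volume. One is the *core* $C_P$, which depends only on the cell. The other is the *rim of $y$*, namely $yU- C_P$.

Let $\nu$ be the distribution of $(y,y\xi)$, where $y$ is a Haar point and $\xi$ is an independent uniform element of $U$. This is the uniform distribution on $\{(y,z):d(y,z)<\eta\}$, so it is symmetric in its two co-ordinates. We have $\nu=\frac12(\nu_{\rm core}+\nu_{\rm rim})$, where $\nu_{\rm core}$ and $\nu_{\rm rim}$ are obtained by choosing a Haar point $y$ and then a uniform point of its core or its rim.

Now toss a fair coin, independently of $(y_0,y_4)$. These two points have the same core.

- On heads, choose $y_1$ uniformly in the core, set $y_2=y_4$, and choose $y_3$ uniformly in the rim of $y_4$.
- On tails, choose $y_1$ uniformly in the rim of $y_0$, set $y_2=y_0$, and choose $y_3$ uniformly in the core.

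Conditional on the coin, the adjacent pairs have the following distributions.

| | $(y_0,y_1)$ | $(y_2,y_1)$ | $(y_2,y_3)$ | $(y_4,y_3)$ |
|---|---|---|---|---|
| heads | $\nu_{\rm core}$ | $\nu_{\rm core}$ | $\nu_{\rm rim}$ | $\nu_{\rm rim}$ |
| tails | $\nu_{\rm rim}$ | $\nu_{\rm rim}$ | $\nu_{\rm core}$ | $\nu_{\rm core}$ |

Each column averages to $\nu$. As $\nu$ is symmetric, every pair $(y_{j-1},y_j)$ has distribution $\nu$. Take $\xi_j$ to be the unique element of $U$ with $y_j=y_{j-1}\xi_j$. $\square$

## 4. The co-compact case

In this section, $F$ is the free group on $S$, and $r$ is the relator of $\Pi$.

*Proof of Theorem 1.3.* Put $c_j=\phi([a_j,b_j])$. Let $p_0=1$, and let $p_j=c_1\cdots c_j$ for $1\le j\le4$. Then $p_{j-1}^{-1}p_j=c_j$ and $c_0p_4=1$.

The elements $\phi(a_j)$ and $\phi(b_j)$ are loxodromic with distinct axes. So, by Lemma 3.2, there is $\eta\in(0,\eta_0)$ such that, for $d(\xi,1)<\eta$ and $1\le j\le4$,
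$$p_{j-1}^{-1}\,\xi\,p_j=[A_j(\xi),B_j(\xi)].\tag{2}$$
Here $A_j(\xi)$ and $B_j(\xi)$ depend continuously on $\xi$, and are at distance less than $\epsilon/3$ from $\phi(a_j)$ and $\phi(b_j)$ respectively.

Let $\delta$ be given by Lemma 3.3. Partition $X$ into finitely many Borel cells $P$ of diameter less than $\delta$, so small that $P$ and $P\phi(s)$ have diameter less than $\epsilon/3$ for all $s\in S$. Call an ordered pair of cells $(P,Q)$ *$s$-admissible* if $d(x\phi(s),y)<\epsilon/3$ for some $x\in P$ and $y\in Q$.

*Claim 1.* There is a finite set $L$ with an action of $\langle a_0,b_0\rangle$ and an invariant probability measure $\mu$, a cell $P(l)$ for each $l\in L$, and a partition of $X$, up to a null set, into Borel sets $X_l$, such that

1. $(P(l),P(ls))$ is $s$-admissible for $s\in\{a_0,b_0\}$;
2. $m(X_l)=\mu(l)>0$;
3. $X_l\subset P(l)$ and $X_l\,c_0\subset P(l[a_0,b_0])$.

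Label each point of $X$ by its cell. Lemma 3.1, with $A=\phi(a_0)$ and $B=\phi(b_0)$, gives a balanced string with $n=1$. Let $L$, $\mu$ and $P(\cdot)$ be the set, measure and labelling supplied by Lemma 2.1. The last sentence of that lemma gives property 1.

Comparing the first and last labels of the strings shows that, for any cells $Q$ and $Q'$,
$$\mu\{l: P(l)=Q,\ P(l[a_0,b_0])=Q'\}=m(Q\cap Q'c_0^{-1}).$$
Since $m$ has no atoms, we can divide $Q\cap Q'c_0^{-1}$, up to a null set, into sets $X_l$ of measure $\mu(l)$, one for each $l$ counted on the left. This proves the claim.

From now on the labels are the elements of $L$, and the points of $X_l$ have label $l$.

*Claim 2.* There is a labelled $F$-set satisfying (1), such that $(P(l),P(l'))$ is $s$-admissible for every $s\in S$ and every $s$-pair $(l,l')$.

We construct a balanced random string with $n=5$. Choose $l\in L$ according to $\mu$. Then choose $x$ uniformly in $X_l$, and $x'$ uniformly in $X_{l[a_0,b_0]}$. By property 2 and the invariance of $\mu$, both are Haar points, and hence so is $xc_0$. By property 3, $x'$ and $xc_0$ lie in the same cell.

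Apply Lemma 3.3 with $y_0=x'$ and $y_4=xc_0$, and put $v_j=y_jp_j$. Then $v_0=x'$ and $v_4=xc_0p_4=x$. For $1\le j\le4$, the point $v_{j-1}$ is a Haar point independent of $\xi_j$. Writing $A_j=A_j(\xi_j)$ and $B_j=B_j(\xi_j)$, we see from (2) that
$$v_j=v_{j-1}\,p_{j-1}^{-1}\xi_jp_j=v_{j-1}[A_j,B_j].$$

Let block $0$ of the string be
$$l,\quad la_0,\quad la_0b_0,\quad la_0b_0a_0^{-1},\quad l[a_0,b_0].$$
For $1\le j\le4$, let block $j$ consist of the labels of
$$v_{j-1},\quad v_{j-1}A_j,\quad v_{j-1}A_jB_j,\quad v_{j-1}A_jB_jA_j^{-1},\quad v_j.$$
These are all Haar points, so their labels are defined almost surely. Each block starts where the previous one ends; for block $1$, this is because $v_0=x'$ has label $l[a_0,b_0]$. Block $0$ is balanced because $\mu$ is invariant, and the other blocks are balanced by Lemma 3.1.

Let $\Omega$ be the labelled $F$-set supplied by Lemma 2.1. The string of each of its points occurs with positive probability. So the form of block $0$ gives the first two equations in (1). The third holds because the random string both starts and ends with $l$, as $v_4=x\in X_l$.

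For $s\in\{a_0,b_0\}$, admissibility is property 1. For any other $s$, each $s$-pair consists of the labels of two points $y$ and $yg$ with $d(g,\phi(s))<\epsilon/3$. Then $d(y\phi(s),yg)<\epsilon/3$, and admissibility follows from property 3. This proves the claim.

Now apply Lemma 2.2. We obtain a labelled $F$-set with the same $s$-pairs, on which the action factors through $\Pi$. For each of its points $\omega$, let $f(\omega)$ be any point of the cell $P(\lambda(\omega))$. Admissibility and the bounds on the diameters give
$$d\big(f(\omega)\phi(s),f(\omega s)\big)<\epsilon/3+\epsilon/3+\epsilon/3.\qquad\square$$

The remaining step is the stability of convex co-compact groups under perturbation, as in [1, Theorem 1.3]. We include a direct proof.

*Proof of Theorem 1.2.* Take $\Omega$ and $f$ from Theorem 1.3, with $\epsilon$ to be chosen. For $\omega\in\Omega$ and $s\in S$, pick $\psi(\omega,s)\in G$ with
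$$f(\omega)\psi(\omega,s)=f(\omega s),\qquad d(\psi(\omega,s),\phi(s))<\epsilon.$$
Since $F$ is free, $\psi$ extends uniquely to $\Omega\times F$ so that
$$\psi(\omega,uv)=\psi(\omega,u)\,\psi(\omega u,v).\tag{3}$$
Then $f(\omega)\psi(\omega,u)=f(\omega u)$ for all $u\in F$. For each fixed $u$, continuity of the group operations gives
$$\psi(\omega,u)\to\phi(u)\quad\text{as }\epsilon\to0,\tag{4}$$
uniformly in $\omega$ and in all the choices made.

In particular, when $\epsilon$ is small, $\psi(\omega,r)$ lies within $\eta_0$ of $1$. It fixes $f(\omega)$, and so it equals $1$. As $r$ acts trivially on $\Omega$, (3) shows that $\psi$ descends to $\Omega\times\Pi$.

Fix $\omega_0\in\Omega$. Its stabiliser $\Pi'$ has finite index in $\Pi$, and so is the fundamental group of a closed orientable surface of genus at least five. By (3), the map $\rho(\gamma)=\psi(\omega_0,\gamma)$ is a homomorphism from $\Pi'$ to the stabiliser of $f(\omega_0)$ in $G$, which is a conjugate of $\Gamma$.

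*Claim 3.* If $\epsilon$ is sufficiently small, then $\rho$ is injective.

Write $|x-y|$ for distance in $\mathbb H^3$, and put $(x|y)_w=\frac12(|x-w|+|y-w|-|x-y|)$. Since $\mathbb H^3$ is Gromov hyperbolic [2, Chapter III.H], there is $\kappa\geq0$ such that, for all points $w,x,y,z$,
$$\min\{(x|y)_w,(y|z)_w\}\le(x|z)_w+\kappa.\tag{5}$$
Let $o$ be a point of the plane preserved by $\phi(\Pi)$. Choose $D>0$ so that every point of this plane is within $D$ of the orbit of $o$. Put $T=14D+2\kappa$ and $E=5D+\kappa$.

Let $\gamma\in\Pi'$ be non-trivial. To show that $\rho(\gamma)\ne1$, we may replace $\gamma$ by a power, and so assume that $|o-\phi(\gamma)o|\ge T$. Divide the geodesic from $o$ to $\phi(\gamma)o$ into segments with lengths in $[T,2T]$, at points $q_0,\dots,q_k$. Choose $\gamma_i\in\Pi$ with $|q_i-\phi(\gamma_i)o|\le D$, taking $\gamma_0=1$ and $\gamma_k=\gamma$. Put $x_i=\psi(\omega_0,\gamma_i)o$. By (3),
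$$|x_i-x_j|=|o-\psi(\omega_0\gamma_i,\gamma_i^{-1}\gamma_j)o|.$$

If $|i-j|\le2$, then $\phi(\gamma_i^{-1}\gamma_j)$ moves $o$ by at most $4T+2D$. So $\gamma_i^{-1}\gamma_j$ lies in a finite set that is independent of $\gamma$ and $\epsilon$. By (4), we can therefore choose $\epsilon$, independently of $\gamma$, so that $|x_i-x_j|$ is within $3D$ of $|q_i-q_j|$ whenever $|i-j|\le2$. It follows that
$$|x_i-x_{i+1}|>2E,\qquad (x_{i-1}|x_{i+1})_{x_i}\le5D.$$

We show by induction that $(x_0|x_{i+1})_{x_i}\le E$. This is clear for $i=0$. If it holds for $i-1$, then
$$(x_{i-1}|x_0)_{x_i}=|x_{i-1}-x_i|-(x_0|x_i)_{x_{i-1}}>E.$$
But by (5), the smaller of $(x_{i-1}|x_0)_{x_i}$ and $(x_0|x_{i+1})_{x_i}$ is at most $5D+\kappa=E$. This completes the induction. Hence
$$|x_0-x_{i+1}|=|x_0-x_i|+|x_i-x_{i+1}|-2(x_0|x_{i+1})_{x_i}>|x_0-x_i|$$
for $0\le i<k$. So $\rho(\gamma)o=x_k\ne x_0=o$. This proves the claim, and with it Theorems 1.2 and 1.1. $\square$

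## 5. Comments on a question of Bowen

In the language of [1], the map $\gamma\mapsto\psi(\omega_0,\gamma)$ is an arbitrarily small perturbation of $\phi$ that is virtually a homomorphism into a conjugate of $\Gamma$. Up to this conjugation, Bowen's question about surface groups therefore has a positive answer for $\phi$.

Hyperbolic geometry entered the proof of Theorem 1.3 only through Lemma 3.2. The same proof works for a co-compact lattice in any connected Lie group $G$, and any $\phi\colon\Pi\to G$ for which the commutator map is a submersion at $(\phi(a_j),\phi(b_j))$ for $1\le j\le4$. This includes Fuchsian representations into ${\rm PSL}(2,\mathbb R)$, where the method of pairs of pants requires a homological correction [8]. No such correction arises here, because the curves that the last four handles must fill in already bound the finite cover of the first handle constructed in Claim 1.

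We have proved only existence. We make no claim about the genus of the resulting surfaces, or about the finer counting and equidistribution results that pairs of pants provide.
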